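\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \eps {\varepsilon}
\def \S {\mathcal S}
\def \Vol {\mathrm{Vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Exponential convergence of Steiner symmetrizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Klartag's conjecture that $Cn\log\frac1\eps$ Steiner symmetrizations bring any convex body in $\RR^n$ to within $\eps$ of a Euclidean ball. The previous estimate was $Cn^4\log^2\frac1\eps$. All but the first $3n$ directions may be chosen independently at random, and for such directions the estimate is sharp. Carefully chosen directions do better than conjectured: $9n$ symmetrizations achieve $\eps=Cn^{-c}$, and $C\log\frac1\eps$ symmetrizations suffice when $\eps$ is small in terms of $n$. These two bounds are optimal up to a numerical factor.
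\end{abstract}

\section{Introduction}

Let $n\ge2$. We write $D$ for the Euclidean unit ball in $\RR^n$, $\sigma$ for the uniform probability measure on $S^{n-1}$, and $\pi_u$ for the reflection in the hyperplane $u^\perp$, where $u\in S^{n-1}$. The Steiner symmetrization $S_uK$ of a compact set $K$ replaces each non-empty intersection of $K$ with a line parallel to $u$ by a closed segment of the same measure, centered on $u^\perp$. It preserves volume, convexity and inclusions, and it fixes the balls $rD$. Suitable iterations of it take any convex body to a ball in the limit, and our subject is the number of steps this requires. Let $N(n,\eps)$ be the least number of Steiner symmetrizations by which every convex body $K\subset\RR^n$ can be transformed into a body $\tilde K$ with
$$ (1-\eps)rD\subset\tilde K\subset(1+\eps)rD,\qquad \text{where } \Vol(rD)=\Vol(K). $$

Hadwiger \cite{H} showed that $N(n,\eps)\le(C\sqrt n/\eps^2)^n$. Bourgain, Lindenstrauss and Milman \cite{BLM} reached a bounded distance from a ball in $Cn\log n$ steps, and Klartag and Milman \cite{KM} removed the logarithm:

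\begin{theorem}\label{KM}
Any convex body $K\subset\RR^n$ with $\Vol(K)=\Vol(D)$ can be transformed by $3n$ Steiner symmetrizations into a body $\tilde K$ with $R_0^{-1}D\subset\tilde K\subset R_0D$, where $R_0\ge2$ is a numerical constant.
\end{theorem}

In \cite{K2}, Klartag solved the corresponding problem for Minkowski symmetrization with $Cn\log\frac1\eps$ steps. He deduced that $N(n,\eps)\le Cn^4\log^2\frac1\eps$, and conjectured that the Minkowski bound holds for Steiner symmetrization too. As far as we know, his estimate has not been improved, even in a fixed dimension. Florentin and Segal \cite{FS} obtained a weaker bound by a direct method. Our main result confirms the conjecture.

\begin{theorem}\label{main}
For $n\ge2$ and $0<\eps<\frac12$,
$$ N(n,\eps)\le Cn\log\frac1\eps $$
where $C>0$ is a numerical constant.
\end{theorem}

By \emph{random} symmetrizations we mean that the directions are independent and distributed according to $\sigma$. Coupier and Davydov \cite{CD} proved that $m$ random Steiner symmetrizations of a convex body leave an error of order $e^{-c(n)\sqrt m}$. Burchard and Fortier \cite{BF} proved power-law rates without convexity. They asked whether the convergence is exponential, and how it depends on the dimension. Theorem \ref{main} follows at once from Theorem \ref{KM} and the next result.

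\begin{theorem}\label{random}
Let $R\ge2$, $0<\eps<\frac12$, and let $K$ be a convex body with $\Vol(K)=\Vol(D)$ and $R^{-1}D\subset K\subset RD$. Apply at least $Cn\log\frac R\eps$ random Steiner symmetrizations to $K$. Then with probability at least $1-\eps$, the resulting body satisfies $(1-\eps)D\subset\tilde K\subset(1+\eps)D$.
\end{theorem}

Here the order $n\log\frac1\eps$ cannot be improved, already for $R=2$. We also obtain exponential convergence in measure for arbitrary compact sets (Proposition \ref{inertia}).

When the directions may be chosen freely, simple examples show only that $N(n,\eps)\ge c(n+\log\frac1\eps)$; see the remarks at the end of the paper, and \cite{BG} for earlier lower bounds. We prove that this lower bound is the correct order at both ends of the range of $\eps$.

\begin{theorem}\label{nine}
Any convex body $K\subset\RR^n$ with $\Vol(K)=\Vol(D)$ can be transformed by $9n$ Steiner symmetrizations into a body $\tilde K$ with
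$$ (1+Cn^{-c})^{-1}D\subset\tilde K\subset(1+Cn^{-c})D $$
where $c,C>0$ are numerical constants.
\end{theorem}

\begin{theorem}\label{small}
For $0<\eps<\frac12$ we have $N(n,\eps)\le C\log\frac1\eps+C_n$, where $C$ is a numerical constant and $C_n$ depends only on $n$.
\end{theorem}

Thus $N(n,\eps)$ is equivalent to $n+\log\frac1\eps$, up to numerical constants, both for $\eps\ge n^{-c}$ and for $\eps\le\eps_0(n)$. We do not determine its order between these two ranges.

\medskip
The proof of Theorem \ref{random} has two parts. A rearrangement inequality shows that a random symmetrization contracts the excess moment of inertia by the factor $1-\frac1n$. This makes the body almost round in most directions. The remaining directions are treated through an isoperimetric inequality for random reflections: the rarer the bad directions are, the faster they disappear. Theorems \ref{nine} and \ref{small} need further arguments, which occupy Sections \ref{linear} and \ref{fixed}.

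For a convex body $K$ with the origin in its interior, $h_K$ is the support function, $\|\cdot\|_K$ is the gauge and $\rho_K=1/\|\cdot\|_K$ is the radial function. The means of $h_K$ and $\|\cdot\|_K$ on the sphere are $M^*(K)$ and $M(K)$. We set $\tau_uf=\frac12(f+f\circ\pi_u)$, and use the standard facts
\begin{equation}\label{basic}
K\cap\pi_uK\subset S_uK,\quad h_{S_uK}\le\tau_uh_K,\quad \Vol(S_uA\cap S_uB)\ge\Vol(A\cap B),
\end{equation}
the last one for all compact $A,B$. We also use concentration on the sphere \cite{L}: if $F$ is $L$-Lipschitz on $S^{n-1}$ with mean $\bar F$, then
\begin{equation}\label{conc}
\int e^{s(F-\bar F)}d\sigma\le e^{Cs^2L^2/n}\quad(s\in\RR),\qquad \|F-\bar F\|_p\le CL\sqrt{p/n}\quad(p\ge1).
\end{equation}
The letters $c,C$ stand for positive numerical constants, and $C_n$ for constants depending only on $n$. They may change from line to line.

\section{Decay of the moment of inertia}

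For a compact set $A$ with $\Vol(A)=\Vol(D)$, put
$$ I(A)=\frac1{\Vol(D)}\left(\int_A|x|^2dx-\int_D|x|^2dx\right)=\frac1{\Vol(D)}\int_{A\triangle D}\left||x|^2-1\right|dx. $$

\begin{proposition}\label{inertia}
If $u$ is distributed according to $\sigma$, then
$$ \EE\,I(S_uA)\le\left(1-\frac1n\right)I(A). $$
\end{proposition}

\emph{Proof:} Let $\ell_u(x)$ be the measure of $A\cap(x+\RR u)$, and let $J(A)=\EE\int_{u^\perp}\ell_u^3$. The symmetrization does not change the integral of $|x|^2-\langle x,u\rangle^2$, and $\int_{S_uA}\langle x,u\rangle^2dx=\frac1{12}\int_{u^\perp}\ell_u^3$. Hence
\begin{equation}\label{identity}
\EE\int_{S_uA}|x|^2dx=\left(1-\frac1n\right)\int_A|x|^2dx+\frac{J(A)}{12}.
\end{equation}
Subtracting the same identity for $D$, we see that it suffices to show that $J(A)\le J(D)$. This is a case of a known rearrangement inequality for the X-ray transform (see Christ \cite{C}), whose short proof we recall. We have
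$$ \int_{u^\perp}\ell_u^3=\int_A\ell_u^2=\int_A\int_\RR\int_\RR1_A(x+ru)1_A(x+sru)\,|r|\,dr\,ds\,dx. $$
Averaging over $u$ and setting $z=ru$ gives
$$ J(A)=\frac2{n\Vol(D)}\int_\RR\iint1_A(x)1_A(x+z)1_A(x+sz)\,|z|^{2-n}\,dx\,dz\,ds. $$
By the Brascamp--Lieb--Luttinger inequality \cite{BLL}, for each $s$ the inner integral does not decrease when all four factors are replaced by their symmetric decreasing rearrangements (for $n=2$ the last factor is absent). So $J(A)\le J(D)$. \hfill$\square$

\smallskip
\emph{Remark:} Equality holds for translates of $D$. Let $\Delta=\Vol(A\triangle D)/\Vol(D)$. The shell $\{0\le1-|x|^2\le s\}$ has volume at most $\frac{ns}2\Vol(D)$, so $I(A)\ge\frac12\int_0^\infty(\Delta-ns)_+ds=\Delta^2/(4n)$. Consequently, after $m$ random symmetrizations of a compact set $A\subset RD$, we have $\EE\Delta\le2R\sqrt n\,(1-\frac1n)^{m/2}$.

\begin{lemma}\label{bulk}
Let $K$ be a convex body with $\Vol(K)=\Vol(D)$ and $R^{-1}D\subset K\subset RD$. Then
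$$ \int(\log\|\theta\|_K)_+\,d\sigma(\theta)\le CR^2\sqrt{I(K)}. $$
\end{lemma}

\emph{Proof:} The function $g=\rho_K^n$ is a probability density with respect to $\sigma$. Let $H=\int g\log g\,d\sigma$. Since $\rho_K^2-1\ge\frac2n\log g$,
$$ I(K)=\frac n{n+2}\int g\,(\rho_K^2-1)\,d\sigma\ge\frac{2H}{n+2}\ge\frac Hn. $$
The function $F=(\log\|\cdot\|_K)_+$ is $R^2$-Lipschitz on the sphere. By Jensen's inequality and (\ref{conc}), $s\int(\bar F-F)g\,d\sigma\le H+Cs^2R^4/n$ for all $s>0$. Thus $\bar F\le\int Fg\,d\sigma+CR^2\sqrt{H/n}$. Finally, Pinsker's inequality gives $\int Fg\,d\sigma\le\frac1n\int(1-g)_+d\sigma\le\sqrt H/n$. \hfill$\square$

\section{Decay of $L_p$ norms}

We first show that a random reflection tends to move a point out of a small set. Denote $\Gamma_u=\{x\,;\,|\langle x,u\rangle|\ge|x|/(4\sqrt n)\}$. The use of subadditivity below follows Kindler and O'Donnell \cite{KO}.

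\begin{lemma}\label{isop}
Let $1\le\lambda\le n$ and let $A\subset S^{n-1}$ satisfy $\sigma(A)\le e^{-\lambda}$. If $x,u$ are independent and distributed according to $\sigma$, then
$$ \PP\left(x\in A\cap\Gamma_u,\ \pi_ux\notin A\right)\ge c\sqrt{\lambda/n}\ \sigma(A). $$
\end{lemma}

\emph{Proof:} Let $(x,v)$ be a uniformly distributed orthonormal pair, and let $q(s)=\PP(x\in A,\ x\cos s+v\sin s\notin A)$. By rotation invariance, $q$ is even and subadditive. Let $s_0=1/\sqrt n$, and let $\bar q$ be the average of $q$ on $[s_0,2s_0]$. For $0\le s\le s_0/2$, averaging $q(s)\le q(s+t)+q(t)$ over $t\in[s_0,\frac32s_0]$ gives $q(s)\le4\bar q$. Therefore
\begin{equation}\label{subadd}
q(s)\le4(1+2s\sqrt n)\,\bar q\qquad(s\ge0).
\end{equation}
The heat semigroup $P_t$ on $S^{n-1}$ satisfies $\|P_tf\|_2\le\|f\|_p$ for $p=1+e^{-2(n-1)t}$ (see \cite{MW}, and \cite{W} for $n=2$). With $T=1/((n-1)\lambda)$ this yields
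$$ \langle1_A,P_T1_A\rangle=\|P_{T/2}1_A\|_2^2\le\sigma(A)^{1+\tanh\frac1{2\lambda}}\le e^{-\tanh\frac12}\sigma(A)\le\tfrac23\sigma(A). $$
So $\EE q(S)\ge\sigma(A)/3$, where $S\in[0,\pi]$ is the angle between the positions of the associated Brownian motion at times $0$ and $T$. Since $\EE\cos S=e^{-1/\lambda}$, we have $\EE S\le C/\sqrt\lambda$, and (\ref{subadd}) gives $\bar q\ge c\sqrt{\lambda/n}\,\sigma(A)$.

The angle $s$ between $x$ and $\pi_ux$ satisfies $\sin\frac s2=|\langle x,u\rangle|$. Its density is proportional to $\cos^{n-2}\frac s2$, and hence is at least $c\sqrt n$ on $[s_0,2s_0]$. For such $s$ we have $x\in\Gamma_u$. Conditioned on $s$, the event $\{x\in A,\pi_ux\notin A\}$ has probability $q(s)$. The probability in the lemma is thus at least $c\bar q$. \hfill$\square$

\medskip
In the rest of this section, $K$ is a convex body with the origin in its interior, and $f_K$ denotes either one of the two functions
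$$ f_K=\log\|\cdot\|_K\qquad\text{or}\qquad f_K=h_K-1 $$
on the sphere. For $p\ge1$ and $r\ge0$ let $\Phi_{p,r}(K)=\int(f_K-r)_+^p\,d\sigma$. The rate in the next proposition does not depend on $p$.

\begin{proposition}\label{step}
For every $u$ we have $\Phi_{p,r}(S_uK)\le\Phi_{p,r}(K)$. If $p\ge2$ and $\sigma\{f_K>r\}\le e^{-\lambda}$ with $1\le\lambda\le n$, then for a random $u$,
$$ \EE\,\Phi_{p,r}(S_uK)\le\left(1-c\frac\lambda n\right)\Phi_{p,r}(K). $$
\end{proposition}

\emph{Proof:} Write $\Phi=\Phi_{p,r}(K)$ and $\Delta_u=\Phi-\Phi_{p,r}(S_uK)$.

\noindent\emph{Case 1:} $f_K=h_K-1$. Monotonicity follows from (\ref{basic}) and convexity. Let $p\ge2$ and $g=(f_K-r)_+^{p/2}$. Then $(f_{S_uK}-r)_+^{p/2}\le\tau_ug$, so $\Delta_u\ge\frac14\|g-g\circ\pi_u\|_2^2$. Apply Lemma \ref{isop} to the level sets of $g^2$, and then the Cauchy--Schwarz inequality:
$$ c\sqrt{\lambda/n}\,\Phi\le\EE\int|g^2-g^2\circ\pi_u|\,d\sigma\le4\sqrt{\Phi\,\EE\Delta_u}. $$

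\noindent\emph{Case 2:} $f_K=\log\|\cdot\|_K$. By scaling, assume that $r=0$. In polar coordinates,
$$ \Phi=\int_{\RR^n\setminus K}\psi(|x|^2)\,dx,\qquad\psi(v)=c_{n,p}\,v^{-n/2}\left(\log\tfrac1v\right)^{p-1}1_{\{v<1\}}, $$
for some $c_{n,p}>0$. Fix $u$ and let $K'=S_uK$. On a line $y+\RR u$, with $0\ne y\in u^\perp$, write $w(t)=\psi(|y|^2+t^2)$, and let $2t_0\ge0$ be the common length of the chords of $K$ and $K'$. The function $w$ is even and non-increasing in $|t|$. So $w(t)-w(t_0)$ is non-negative on $K'$ and non-positive outside it, and
\begin{equation}\label{drop}
\Delta_u=\iint(1_{K'}-1_K)(w(t)-w(t_0))\,dt\,dy=\iint_{K\triangle K'}|w(t)-w(t_0)|\,dt\,dy.
\end{equation}
This proves monotonicity.

Now let $p\ge2$, so that $\psi$ is convex. The line meets $\Gamma_u$ in a set of the form $\{|t|\ge t_1\}$. Put $W(t)=\int_t^\infty w$. We claim that
\begin{equation}\label{hazard}
w(t)^2\le C|w'(t)|\,W(t)\qquad\text{if } t\ge t_1 \text{ and } w(t)>0.
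\end{equation}
Indeed, let $v=|y|^2+t^2$ and $b=\psi(v)/(2|\psi'(v)|)=t\,w(t)/|w'(t)|$. Since $v^{n/2}\psi(v)$ is non-increasing, $b\le v/n\le16t^2$. By convexity, $\psi\ge\psi(v)/2$ on $[v,v+b]$. Thus $W(t)\ge\frac12w(t)(\sqrt{t^2+b}-t)\ge c\,w(t)\,b/t$, which is (\ref{hazard}).

For $0<s<\frac12$, consider the interval $J=\{t\ge t_1\,;\,|w(t)-w(t_0)|<s\,w(t)\}$. If $t\in J$ and $t<t_0$, then $[t,t_0]\subset J$. Hence $W\le W(t_0)+\int_Jw$ on $J$. The oscillation of $\log w$ on $J$ is at most $Cs$, so by (\ref{hazard}),
$$ \int_Jw\le C\int_J\frac{|w'|}w\,W\le Cs\left(W(t_0)+\int_Jw\right). $$
When $s$ is smaller than a numerical constant, this gives $\int_Jw\le CsW(t_0)$. Note that $2\int W(t_0)\,dy=\Phi_{p,0}(K')\le\Phi$. Using (\ref{drop}) for the points with $|t|\notin J$, we obtain
\begin{equation}\label{flux}
\int_{(K\triangle K')\cap\Gamma_u}\psi(|x|^2)\,dx\le\frac{\Delta_u}s+Cs\,\Phi.
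\end{equation}

If $x\notin K$ and $\pi_ux\in K$, then one of these two points lies in $K\triangle K'$, because $\pi_uK'=K'$. For each $0<a<1$, the set $\{\theta\in S^{n-1};\,a\theta\notin K\}$ has measure at most $e^{-\lambda}$. Apply Lemma \ref{isop} to these sets, integrate over $a$, and use (\ref{flux}):
$$ c\sqrt{\lambda/n}\,\Phi\le\EE\int_{\Gamma_u\cap(\pi_uK\setminus K)}\psi(|x|^2)\,dx\le\frac{2\,\EE\Delta_u}s+Cs\,\Phi. $$
Taking $s$ to be a small multiple of $\sqrt{\lambda/n}$ gives $\EE\Delta_u\ge c\frac\lambda n\Phi$. \hfill$\square$

\medskip
We now pass from $L_1$ to $L_\infty$ by doubling $p$ repeatedly.

\begin{proposition}\label{sup}
Let $R\ge2$, $0<\delta\le R^{-2}$ and $R^{-1}D\subset K\subset RD$. Assume that $\int(f_K)_+d\sigma\le\delta^2/2$. Then with probability at least $1-2\delta$, the body $\tilde K$ obtained from $K$ by $Cn\log\frac1\delta$ random Steiner symmetrizations satisfies $\max f_{\tilde K}\le C\sqrt\delta$.
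\end{proposition}

\emph{Proof:} Throughout the process, the function $f$ of the current body is $R^2$-Lipschitz and at most $R$. Let $p_0=\max\{1,c\delta^6n\}$, $p_i=2^ip_0$ and $r_i=i\delta$. Consider the condition
\begin{equation}\label{cond}
\Phi_{p_i,r_i}\le\delta^{2p_i}.
\end{equation}
For $i=0$ it holds initially, by the hypothesis and (\ref{conc}), if $c$ is small.

Once (\ref{cond}) holds for some $i$, it holds at all later times, and then $\sigma\{f>r_{i+1}\}\le\delta^{p_i}$. So Proposition \ref{step} applies to $\Phi_{p_{i+1},r_{i+1}}$ at every later step, with $\lambda=\min\{n,p_i\log\frac1\delta\}\ge1$. This quantity starts below $R^{2p_i}\le\delta^{-2p_i}$. After
$$ C\,\frac n\lambda\,p_i\log\frac1\delta\le C\left(n+p_i\log\frac1\delta\right) $$
further steps its expectation is at most $\delta^{5p_i}$. At that time (\ref{cond}) holds for $i+1$, except with probability $\delta^{p_i}$.

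Let $k$ be the first index with $p_k\ge n$. Then $k\le C\log\frac1\delta$ and $\sum_{i<k}p_i\le2n$. Hence (\ref{cond}) holds for $i=k$ after $Cn\log\frac1\delta$ steps, except with probability $\sum_i\delta^{p_i}\le2\delta$. Suppose that at this time $\max f=r_k+2a$ with $a>0$. Then $f\ge r_k+a$ on a cap of Euclidean radius $a/R^2\le1$, whose measure is at least $(a/3R^2)^n\ge(a/3R^2)^{p_k}$. By (\ref{cond}), $a^2\le3R^2\delta^2\le3\delta$. Since $r_k\le C\delta\log\frac1\delta$, the proposition follows. \hfill$\square$

\section{Proof of the random symmetrization result}

One more lemma is needed, in order to pass from the inscribed ball to the circumscribed one.

\begin{lemma}\label{width}
Let $0<\delta\le\frac12$, and let $K$ be a convex body with $\Vol(K)=\Vol(D)$ and $(1-\delta)D\subset K\subset RD$. Then $M^*(K)\le1+3R\sqrt\delta$.
\end{lemma}

\emph{Proof:} Let $s=R/\sqrt\delta$. A point of $K$ maximizing $\langle\cdot,\theta\rangle$ lies within distance $R$ of the line $\RR\theta$, so $\rho_{K+sD}(\theta)\ge h_K(\theta)+\sqrt{s^2-R^2}$. Also, $K+sD\subset(1+\frac s{1-\delta})K$. Therefore
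$$ M^*(K)+s-\frac{R^2}s\le\left(\int\rho_{K+sD}^n\,d\sigma\right)^{1/n}\le1+s+2s\delta, $$
which is the required inequality. \hfill$\square$

\medskip
\emph{Proof of Theorem \ref{random}:} Let $\eta=(\eps/R)^{C_0}$, where $C_0$ is a large numerical constant. We divide the process into three stages, each of $Cn\log\frac1\eta$ steps.

Initially $I(K)\le R^2$. By Proposition \ref{inertia}, after the first stage $I\le\eta$, except with probability $\eta$. By Lemma \ref{bulk}, the current body then satisfies $\int(\log\|\cdot\|)_+d\sigma\le CR^2\sqrt\eta\le\frac12\eta^{2/5}$.

In the second stage apply Proposition \ref{sup} to $f=\log\|\cdot\|$, with $\delta=\eta^{1/5}$. From then on the body contains $(1-C\eta^{1/10})D$. By Lemma \ref{width}, its support function satisfies
$$ \int(h-1)_+d\sigma\le M^*-1+C\eta^{1/10}\le CR\eta^{1/20}\le\tfrac12\eta^{1/25}. $$

In the third stage apply Proposition \ref{sup} to $f=h-1$, with $\delta=\eta^{1/50}$. The body is now contained in $(1+C\eta^{1/100})D$. The total probability of failure is at most $5\eta^{1/50}\le\eps$, and further symmetrizations preserve both inclusions. This proves Theorem \ref{random}, and with it Theorem \ref{main}. \hfill$\square$

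\smallskip
\emph{Remark:} Let $K=D+z$ with $|z|=\frac12$. Each symmetrization projects the center $z$ onto $u^\perp$, and so decreases $\log|z|$ by at most $C/n$ in expectation. After $m$ random steps, $|z|\ge\frac12e^{-Cm/n}$ with probability at least $\frac23$. Hence $cn\log\frac1{2\eps}$ random symmetrizations are necessary in Theorem \ref{random}.

\section{A linear number of symmetrizations}\label{linear}

In this section we prove Theorem \ref{nine}, symmetrizing along orthonormal bases. We may assume that $n$ exceeds a large numerical constant.

The first task is to bring $M(K)$ close to one. For this we need a conditional central limit theorem, whose proof follows the usual route from a thin shell estimate to Gaussian marginals (cf.\ \cite{K3}). For $0<\delta\le1$, call a probability density $e^{-\phi}$ \emph{$\delta$-regular} if $\phi-\frac\delta2|x|^2$ is convex and $\phi-\frac1\delta|x|^2$ is concave. This property passes to conditional densities on affine subspaces. It also passes to marginals, by the inequalities of Pr\'ekopa and H\"older. Under such a density, an $L$-Lipschitz function has variance at most $L^2/\delta$ \cite{BL}. We write $H$ for differential entropy.

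\begin{lemma}\label{clt}
Let $X$ be a random vector in $\RR^n$ with a $\delta$-regular density. There is an orthonormal basis $u_1,\dots,u_n$ such that, with $X_j=\langle X,u_j\rangle$ and $a_j^2=\EE\,\mathrm{Var}(X_j\,|\,X_{j+1},\dots,X_n)$,
$$ \sum_{j=1}^n\frac12\log(2\pi ea_j^2)\le H(X)+C\delta^{-C}n^{17/18}. $$
\end{lemma}

\emph{Proof:} We write $\lesssim$ for an inequality up to a factor $C\delta^{-C}$. Choose the basis uniformly at random. By the chain rule for entropy, it suffices to show that
$$ D_j=\tfrac12\log(2\pi ea_j^2)-H(X_j\,|\,X_{j+1},\dots,X_n) $$
has expectation $\lesssim j^{-1/18}$.

Fix $u_{j+1},\dots,u_n$ and let $F$ be their orthogonal complement, so that $u=u_j$ is uniform on the sphere of $F$. Let $X_F$ and $Y$ be the projections of $X$ onto $F$ and $F^\perp$, and put
$$ m(y)=\EE(X_F\,|\,Y=y),\qquad Z=X_F-m(Y),\qquad a^2=\EE|Z|^2/j. $$
For unit vectors $e\in F$ and $v\in F^\perp$,
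$$ |\partial_v\langle m,e\rangle|=\left|\mathrm{Cov}\big(\langle X,e\rangle,\partial_v\phi(X)\,\big|\,Y=y\big)\right|\le2\delta^{-2}. $$
So $|Z|$ is a $3\delta^{-2}$-Lipschitz function of $X$, and $\EE(|Z|-a\sqrt j)^2\le2\,\mathrm{Var}|Z|\lesssim1$.

Let $p$ be the conditional density of $\langle Z,u\rangle$ given $Y$ and $u$, and let $q$ be the density of $N(0,a^2)$. The density $p$ is centered and $\delta$-regular, so its variance lies in $[\delta/2,1/\delta]$. Hence so does $a^2$, and $q$ is $\delta$-regular as well. For both densities the mode, the maximum and the fourth moment are $\lesssim1$ in absolute value, and
\begin{equation}\label{regular}
|\log p(z)|+|\log q(z)|\lesssim1+z^2,\qquad|\hat p(s)|+|\hat q(s)|\lesssim1/|s|.
\end{equation}
The second estimate holds because $\|p'\|_1=2\max p$.

Let $j\ge2$. For fixed $Y$, the characteristic function $\hat p(s)$ is $|s|\delta^{-1/2}$-Lipschitz in $u$, so its variance in $u$ is $\lesssim s^2/j$. Its mean in $u$ is $\EE(e^{is|Z|\xi}\,|\,Y)$, where $\xi$ is a coordinate of an independent uniform point of $S^{j-1}$. On the other hand, $\hat q(s)=\EE e^{isa|G|\xi}$, where $G$ is an independent standard Gaussian vector in $\RR^j$. As $\EE\xi^2=1/j$ and $\EE(|Z|-a|G|)^2\lesssim1$, we get $\EE|\hat p(s)-\hat q(s)|^2\lesssim s^2/j$. By (\ref{regular}) and Plancherel's theorem,
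$$ \EE\|p-q\|_2^2\lesssim\int_\RR\min\{s^2/j,\,s^{-2}\}\,ds\lesssim j^{-1/4}, $$
and this bound is trivial for $j=1$. For any $T\ge1$,
$$ \int p\log\frac pq\le\int(p-q)\log\frac pq\lesssim\int|p-q|(1+z^2)\,dz\lesssim T^{5/2}\|p-q\|_2+T^{-2}. $$
The average of the left-hand side over $Y$ is at least $D_j$, since $\log a^2+a_j^2/a^2\ge\log(ea_j^2)$. It remains to take $T=j^{1/36}$. \hfill$\square$

\medskip
The next proof uses the fact that Steiner symmetrization removes a conditional mean; compare Vitale \cite{V}.

\begin{proposition}\label{meannorm}
Let $K$ be a convex body with $\Vol(K)=\Vol(D)$ and $R_0^{-1}D\subset K\subset R_0D$. There are $2n$ Steiner symmetrizations that transform $K$ into a body $K'$ with $M(K')\le1+Cn^{-c}$.
\end{proposition}

\emph{Proof:} Take $\delta=n^{-c}$, with $c$ so small that the error term in Lemma \ref{clt} is at most $C\delta n$. Let $L=\sqrt nK$, let $d(x)$ be the distance from $x$ to $L$, and let $X$ have density proportional to $e^{-\phi}$, where
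$$ \phi(x)=\frac\delta2|x|^2+\frac1{2\delta}d(x)^2. $$
This density is $\delta$-regular. It is at most $e^{C\delta n}/\Vol(L)$, because $\phi\ge0$ everywhere and $\phi\le C\delta n$ on $L$. By convexity, $\EE\phi(X)\le\EE\langle X,\nabla\phi(X)\rangle=n$, so $\EE d(X)^2\le2\delta n$. Since $\|x\|_L\le1+R_0d(x)/\sqrt n$ and $\int e^{-n\|x\|_L}dx=n!\,n^{-n}\Vol(L)$,
$$ H(X)\le n\,\EE\|X\|_L+\log\int e^{-n\|x\|_L}dx\le\log\Vol(L)+C\sqrt\delta\,n. $$

Use coordinates in the basis given by Lemma \ref{clt}. Let $m_j(x_{j+1},\dots,x_n)$ be the conditional mean of $X_j$ given the later coordinates, and define
$$ \mathcal E=\Big\{\sum_j\frac{x_j^2}{a_j^2}\le(1+\sqrt\delta)n\Big\},\qquad T=\Big\{\sum_j\frac{(x_j-m_j)^2}{a_j^2}\le(1+\sqrt\delta)n\Big\}. $$
Since $\Vol(\sqrt nD)\le(2\pi e)^{n/2}$, the lemma gives $\Vol(\mathcal E)\le e^{C\sqrt\delta n}\Vol(L)$. By Markov's inequality, $\PP(X\in T)\ge\sqrt\delta/2$ and $\PP(d(X)^2>8\sqrt\delta n)\le\sqrt\delta/4$. Together with the bound on the density, this shows that for $\eta=C\delta^{1/4}$,
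$$ \Vol\big((1+\eta)L\cap T\big)\ge e^{-\eta n}\Vol(L),\qquad\Vol(\mathcal E)\le(1+\eta)^n\Vol(L). $$

The set $T$ is compact. In its defining inequality $x_1$ occurs only in the first term, so $S_{u_1}$ replaces $m_1$ by zero. After that $x_2$ occurs only in the second term, and so on. Thus $S_{u_n}\cdots S_{u_1}T=\mathcal E$. Another $n$ symmetrizations turn the ellipsoid $\mathcal E$ into a centered ball \cite[Lemma 2.6]{KM}. Let $K'$ be the result of applying these $2n$ symmetrizations to $K$. By (\ref{basic}), $\Vol(K'\cap D)\ge e^{-2\eta n}\Vol(D)$.

The function $F=(\|\cdot\|_{K'}-1)_+$ is bounded by $R_0$ on the sphere and is $R_0$-Lipschitz. Splitting the sphere according to whether $F\ge\bar F/2$, and using (\ref{conc}),
$$ e^{-2\eta n}\le\int(1+F)^{-n}d\sigma\le e^{-cn\bar F}+e^{-cn\bar F^2}. $$
Hence $M(K')\le1+\bar F\le1+C\sqrt\eta$. \hfill$\square$

\medskip
The second task is to replace the mean of the gauge by its maximum. Fix an orthonormal basis $u_1,\dots,u_n$ and a point $x=\sum x_ju_j$. We say that a random vector $W=\sum w_ju_j$, with finitely many values, is \emph{dominated by $x$} if for every $j$,
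$$ |w_j|\le2|x_j|,\qquad\EE(w_j\,|\,w_{j+1},\dots,w_n)=0,\qquad\EE(w_j^2\,|\,w_{j+1},\dots,w_n)\le x_j^2. $$

\begin{lemma}\label{mart}
Let $K$ be a convex body with the origin in its interior, let $K'=S_{u_n}\cdots S_{u_1}K$ and let $x\in\RR^n$. There are $W$ and $W'$, both dominated by $x$, such that
$$ \|x\|_{K'}\le\EE\|W\|_K,\qquad h_{K'}(x)\le\EE h_K(W'). $$
\end{lemma}

\emph{Proof:} By (\ref{basic}) we may take $W'=\sum\pm x_ju_j$ with independent symmetric signs. For the gauge, consider a single symmetrization and a point $y+au$ with $y\perp u$. We claim that there is a random variable $w$ with at most two values, such that $\EE w=0$, $\EE w^2\le a^2$, $|w|\le2|a|$ and
$$ \|y+au\|_{S_uK}\le\EE\|y+wu\|_K. $$
If $a=0$ take $w=0$. Otherwise we may assume that $a>0$. The function $\varphi(s)=\|y+su\|_K$ is convex and tends to infinity with $|s|$, so $\varphi(s-a)=\varphi(s+a)$ for some $s$. Call this value $v$. The chord of $vK$ over $y$ has length at least $2a$, so $\|y+au\|_{S_uK}\le v$. If $|s|\le a$, let $w$ be the mean zero variable with values $s\pm a$; its variance is $a^2-s^2$. If $|s|>a$, then $\varphi(0)\ge v$ by convexity, and we take $w=0$. The lemma follows by applying the claim to $u_n,u_{n-1},\dots,u_1$ in turn. \hfill$\square$

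\medskip
The vector $W$ depends on the body and on the basis in a way that we do not control. We therefore need a bound that holds for all dominated vectors at once, and obtain it by a replacement argument in the spirit of Lindeberg.

\begin{proposition}\label{replace}
Let $f:\RR^n\to[0,\infty)$ be convex, positively homogeneous and $1$-Lipschitz, with mean $\bar f$ on the sphere. There is an orthonormal basis such that
$$ \EE f(W)\le|x|\bar f+Cn^{-1/10} $$
whenever $|x|\le2$, $\max_j|x_j|\le\frac{\log n}{\sqrt n}$ and $W$ is dominated by $x$.
\end{proposition}

\emph{Proof:} Let $\delta=n^{-1/10}$, $b=2\frac{\log n}{\sqrt n}$ and $k=\lceil n^{3/4}\rceil$. The function $\phi(x)=\inf_z\{f(z)+|x-z|^2/2\delta\}$ is convex and $1$-Lipschitz, its gradient is $\delta^{-1}$-Lipschitz, and $f-\delta\le\phi\le f$. Let $\Omega$ be the set of all $(r,w_{k+1},\dots,w_n)$ with
$$ 0\le r\le3,\qquad|w_j|\le b,\qquad r^2-\sum_{j>k}w_j^2\ge\delta^2. $$

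Fix a point of $\Omega$ and choose the basis uniformly at random. For $k\le j\le n$, let $\theta_j$ be uniform on the unit sphere of $F_j=\mathrm{span}\{u_1,\dots,u_j\}$, and put
$$ y_j=\sum_{i>j}w_iu_i,\qquad r_j=\Big(r^2-\sum_{i>j}w_i^2\Big)^{1/2}, $$
$$ \Psi_j=\EE_\theta\,\phi(y_j+r_j\theta_j),\qquad v_j=\EE_\theta\nabla\phi(y_j+r_j\theta_j). $$
For $j>k$ set $d_j=\Psi_{j-1}-\Psi_j-w_j\langle v_j,u_j\rangle$.

Condition on $u_{j+1},\dots,u_n$. This determines $F_j$, $\Psi_j$ and $v_j$, and makes $d_j$ a function of the uniform unit vector $u_j\in F_j$. This function has mean zero, since $w_ju_j+r_{j-1}\theta_{j-1}$ is distributed as $r_j\theta_j$. Its derivative in a unit direction $e\in F_j\cap u_j^\perp$, computed by rotating the plane of $u_j$ and $e$, equals
$$ w_j\langle v_{j-1}-v_j,e\rangle-r_{j-1}\,\EE_\theta\big[\langle\theta_{j-1},e\rangle\,\langle\nabla\phi(y_{j-1}+r_{j-1}\theta_{j-1}),u_j\rangle\big]. $$
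The coupling $\theta_j=\xi u_j+\sqrt{1-\xi^2}\,\theta_{j-1}$, where $\EE\xi^2=1/j$, gives $|v_{j-1}-v_j|\le C\delta^{-1}(b+j^{-1/2})$. The expectation in the second term is the covariance of a $1$-Lipschitz function and a $3\delta^{-1}$-Lipschitz function of $\theta_{j-1}$, so by (\ref{conc}) its absolute value is at most $C/(\delta j)$. Thus $d_j$ is $C\delta^{-1}(b^2+1/j)$-Lipschitz in $u_j$.

Now $\sum_{j>k}(b^2+1/j)^2/j\le Cn^{-3/2}$. Applying (\ref{conc}) conditionally to each $d_j$, we get
$$ \PP\Big(\sum_{j>k}d_j>\delta\Big)\le\exp(-c\delta^4n^{3/2})=\exp(-cn^{11/10}). $$
As $r_j\ge\delta$, the sum $\sum d_j$ is an $n^C$-Lipschitz function on $\Omega$. A union bound over a net of $e^{Cn\log n}$ points yields a basis for which $\sum d_j\le2\delta$ on all of $\Omega$. We have $\Psi_n\le r\bar f$, and $\phi(y_k)\le\Psi_k$ by convexity. So for this basis, everywhere on $\Omega$,
\begin{equation}\label{path}
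f(y_k)\le r\bar f+3\delta+\sum_{j>k}w_j\langle v_j,u_j\rangle,
\end{equation}
where $v_j$ depends only on $r$ and $w_{j+1},\dots,w_n$.

Let $W=\sum w_ju_j$ be as in the proposition. Take $r=(|x|^2+3\delta^2)^{1/2}$. Let $\tilde w_j=w_j$ if $\sum_{i>j}w_i^2\le|x|^2+\delta^2$, and $\tilde w_j=0$ otherwise. Since $b\le\delta$, the point $(r,\tilde w_{k+1},\dots,\tilde w_n)$ lies in $\Omega$. The $\tilde w_j$ are again martingale differences, so at this point the sum in (\ref{path}) has expectation zero. Chebyshev's inequality for $\sum_j\big(w_j^2-\EE(w_j^2\,|\,w_{j+1},\dots,w_n)\big)$ shows that $\PP(\tilde w\ne w)\le nb^4/\delta^4\le\delta$. As $|W|\le4$,
$$ \EE\Big|W-\sum_{j>k}\tilde w_ju_j\Big|\le4\delta+b\sqrt k\le C\delta. $$
Hence $\EE f(W)\le r\bar f+C\delta\le|x|\bar f+C\delta$. \hfill$\square$

\medskip
\emph{Proof of Theorem \ref{nine}:} By Theorem \ref{KM} and Proposition \ref{meannorm}, after $5n$ symmetrizations we have a body $K$ with $R_0^{-1}D\subset K\subset R_0D$ and $M(K)\le1+Cn^{-c}$. Symmetrize it along the basis $(u_j)$ that Proposition \ref{replace} provides for $f=R_0^{-1}\|\cdot\|_K$, and call the result $K'$. Next, as in \cite{K1}, take an orthonormal basis $(u_i')$ with $|\langle u_i',u_j\rangle|\le\sqrt{2/n}$. For instance, let $\langle u_i',u_j\rangle=n^{-1/2}(\cos\frac{2\pi ij}n+\sin\frac{2\pi ij}n)$. Symmetrize $K'$ along it to obtain $K''$.

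Let $x\in S^{n-1}$. By Lemma \ref{mart}, $\|x\|_{K''}\le\EE\|W\|_{K'}$ for some $W$ dominated by $x$ in the basis $(u_i')$. We have $|W|\le2$ and $\EE|W|\le1$, and by Azuma's inequality,
$$ \PP\Big(\max_j|\langle W,u_j\rangle|>\frac{\log n}{\sqrt n}\Big)\le2n\,e^{-\log^2n/16}\le\frac Cn. $$
On this event $\|W\|_{K'}\le2R_0$. Outside it, Lemma \ref{mart} and Proposition \ref{replace} give $\|W\|_{K'}\le|W|M(K)+Cn^{-1/10}$. Thus $\|x\|_{K''}\le1+Cn^{-c}$, which is the inner inclusion.

By Lemma \ref{width}, $M^*(K'')\le1+Cn^{-c}$. Repeat the last argument for $K''$, with the support function in place of the gauge. After these final $2n$ symmetrizations, the support function is at most $M^*(K'')+Cn^{-1/10}$ on the sphere. \hfill$\square$

\section{Small values of $\eps$}\label{fixed}

Near the ball, Steiner symmetrization acts on the radial function almost like $\tau_u$. As in \cite{K2}, we study $\tau_u$ on the spaces $\S_j$ of spherical harmonics of degree $j$. Only the low degrees decay slowly, and these can be removed exactly. A similar recursion on zeros of zonal functions is used in \cite{BNOZ} to construct designs.

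\begin{lemma}\label{exact}
For any $f\in L_2(S^{n-1})$ and $m\ge1$, there is a product $T$ of at most $C_n+m$ operators $\tau_u$ such that $\|Tf-\bar f\|_2\le(2/3)^{m/2}\|f\|_2$.
\end{lemma}

\emph{Proof:} Fix $k$. We show by induction on $n\ge1$ that some finite product of the $\tau_u$ agrees with averaging over $O(n)$ on all polynomials of degree at most $k$. This is clear for $n=1$. For $n\ge2$ and $e\in S^{n-1}$, the induction hypothesis gives a product $A_e$ that averages such polynomials over $O(e^\perp)$. On $\S_j$, $1\le j\le k$, it is the orthogonal projection onto the zonal harmonic $G_j(\langle\cdot,e\rangle)$, where $G_j$ is the Gegenbauer polynomial. If $\langle e,e'\rangle$ is a zero of $G_j$, the two zonal harmonics are orthogonal, and $A_eA_{e'}$ vanishes on $\S_j$. The product of $k$ such operators annihilates the harmonics of degrees $1,\dots,k$ and commutes with multiplication by $|x|^2$. This completes the induction.

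The operator $g\mapsto\EE\,g\circ\pi_u$ is convolution with an integrable zonal kernel, so its eigenvalue on $\S_j$ tends to zero as $j\to\infty$. Hence there is $k=k(n)$ such that
$$ \EE\|\tau_ug\|_2^2=\tfrac12\|g\|_2^2+\tfrac12\EE\langle g,g\circ\pi_u\rangle\le\tfrac23\|g\|_2^2 $$
for all $g$ orthogonal to $\S_0,\dots,\S_k$. First annihilate the degrees $1,\dots,k$, and then choose $m$ directions one at a time. \hfill$\square$

\begin{lemma}\label{linearize}
Let $K$ be convex with $(1-t)D\subset K\subset(1+t)D$, where $0<t<c$. If $\theta\in S^{n-1}$ and $|\langle\theta,u\rangle|\ge t^{1/4}$, then $|\rho_{S_uK}(\theta)-\tau_u\rho_K(\theta)|\le Ct^{5/4}$.
\end{lemma}

\emph{Proof:} The cosine of the angle between a boundary point of $K$ and a normal at that point is at least $\frac{1-t}{1+t}$. So $\rho_K$ is $C\sqrt t$-Lipschitz on the sphere. Write $x=\rho_{S_uK}(\theta)\theta=y+au$ with $y\perp u$. Then $|a|\ge t^{1/4}/2$ and $|y|<1-t$. So $x$ is an endpoint of the chord of $S_uK$ over $y$, and the endpoints of the chord of $K$ are $x^+=x+su$ and $x^-=\pi_ux+su$ for some $s$. We have
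$$ 4|sa|=\big||x^+|^2-|x^-|^2\big|\le4t,\qquad|x|^2=\tfrac12\big(|x^+|^2+|x^-|^2\big)-s^2. $$
Thus $|s|\le2t^{3/4}$ and $|x|=\frac12(|x^+|+|x^-|)+O(t^{3/2})$. By the Lipschitz bound, $|x^+|$ and $|x^-|$ differ from $\rho_K(\theta)$ and $\rho_K(\pi_u\theta)$ by at most $C\sqrt t\,|s|$. \hfill$\square$

\begin{proposition}\label{super}
For each $n$ there is $t_n\in(0,\frac12)$ with the following property. Let $0<t\le t_n$, and let $K$ be a convex body with $\Vol(K)=\Vol(D)$ and $(1-t)D\subset K\subset(1+t)D$. Then at most $5\log\frac1t$ Steiner symmetrizations transform $K$ into a body satisfying the same inclusions with $t^{1.05}$ in place of $t$.
\end{proposition}

\emph{Proof:} All the estimates below are for $t$ small in terms of $n$. Let $\rho$ and $h$ refer to the current body, and let $f=1-\rho$. Since $\int\rho^nd\sigma=1$, we have $|\bar f|\le C_nt^2$. The band $B_u=\{|\langle\theta,u\rangle|<t^{1/4}\}$ has measure at most $C_nt^{1/4}$. By Lemma \ref{linearize}, a symmetrization therefore replaces $f$ by $\tau_uf$, up to an error of at most $C_nt^{9/8}$ in $L_2$.

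Symmetrize in the directions given by Lemma \ref{exact}, with $m=\lceil2\log\frac1t\rceil$. The $\tau_u$ are contractions, so afterwards
$$ \|f\|_2\le C_nt^2+t^{1.4}+C_nm\,t^{9/8}\le t^{1.11}. $$
The ratio $\Vol(D\setminus K)/\Vol(D)$ lies between $\int f_+d\sigma$ and $n\int f_+d\sigma$, and it does not increase under symmetrization. So at all later times the function $g=(f-t^{1.1})_+$ satisfies
\begin{equation}\label{support}
\sigma\{g>0\}\le C_nt^{0.01}.
\end{equation}

Let $Q_ug$ equal $\max\{g,g\circ\pi_u\}$ on $B_u$, and $\tau_ug$ elsewhere. By (\ref{basic}) and Lemma \ref{linearize}, a symmetrization replaces $g$ by a function that is at most $Q_ug+Ct^{5/4}$. Let $p=20n$. For $a,b\ge0$ we have $(\frac{a+b}2)^p\le(2^{-p}+\frac121_{\{ab>0\}})(a^p+b^p)$. Hence
$$ \EE\|Q_ug\|_p^p\le\Big(2^{1-p}+\sup_\theta\PP\big(g(\pi_u\theta)>0\big)+C_nt^{1/4}\Big)\|g\|_p^p\le\left(\tfrac23\right)^p\|g\|_p^p. $$
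The last inequality uses (\ref{support}) and the absolute continuity of the law of $\pi_u\theta$, which is uniform in $\theta$ by rotation invariance. After $\lceil\log\frac1t\rceil$ suitably chosen symmetrizations, $\|g\|_p\le Ct^{5/4}$. As $g$ is $2$-Lipschitz, integrating over a cap around its maximum gives $\|g\|_\infty^{1+n/p}\le C\|g\|_p$. So $\|g\|_\infty\le Ct^{1.19}$, and from now on the body contains $(1-2t^{1.1})D$.

By monotonicity of mixed volumes, $(1-2t^{1.1})^{n-1}M^*\le1$ from now on, and so $\int(h-1)_+d\sigma\le C_nt^{1.1}$. Thus (\ref{support}) holds at all later times for $g=(h-1-t^{1.09})_+$ as well. A symmetrization replaces this $g$ by a function that is at most $\tau_ug\le Q_ug$. By the preceding paragraph, $\lceil\log\frac1t\rceil$ more steps give $h\le1+2t^{1.09}$. In total we used at most $C_n+4\log\frac1t\le5\log\frac1t$ symmetrizations. \hfill$\square$

\medskip
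\emph{Proof of Theorem \ref{small}:} By Theorem \ref{main}, $C_n$ symmetrizations reach the accuracy $t_n$. Apply Proposition \ref{super} for as long as the accuracy $t$ exceeds $\eps$. The successive values of $\log\frac1t$ form a geometric progression with ratio $1.05$, bounded by $\log\frac1\eps$. So this requires at most $105\log\frac1\eps$ symmetrizations. \hfill$\square$

\medskip
\emph{Remarks:}
\begin{enumerate}
\item We have $N(n,\eps)\ge n-1$. Indeed, let $K$ have the volume of $D$ and contain a very large centered $(n-1)$-dimensional disc. Given $n-2$ directions, some unit vector $\theta$ in the hyperplane of the disc is orthogonal to all of them, and the symmetrizations do not change $h_K(\theta)$.

\item We also have $N(n,\eps)\ge\frac13\log_2\frac1\eps-C$. Suppose that a convex body $K\subset D$ misses a point $x=y+au\in D$, where $y\perp u$, and let $b=\sqrt{1-|y|^2}$. The chord of $K$ over $y$ is shorter than $b+|a|$. So $S_uK$ misses the point $x'=y+\frac{b+|a|}2u$, and $1-|x'|^2\ge\frac12(1-|x|^2)$. Now let $\eps\le\frac18$ and $K=D\cap\{x_1\le1-\eps^{2/3}\}$, whose volume is at least $(1-C\eps)\Vol(D)$. After any $m$ symmetrizations, the body misses a point with $1-|x|^2\ge2^{-m-1}\eps^{2/3}$. To be $\eps$-close to the ball of equal volume, it must have $2^{-m}\eps^{2/3}\le C\eps$.

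\item These two bounds give $N(n,\eps)\ge c(n+\log\frac1\eps)$, which Theorems \ref{nine} and \ref{small} match in their respective ranges. We do not know whether $N(n,\eps)\le C(n+\log\frac1\eps)$ for all $n$ and $\eps$.
\end{enumerate}

\end{document}
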